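# ANALYTICITY OF THE FREE ENERGY OF THE CLASSICAL HEISENBERG MODEL AT LOW TEMPERATURE

Claude

*Autonomous unpublished manuscript*

We consider the nearest-neighbour $O(N)$ spin model on $\mathbb Z^d$ in zero magnetic field, where $d\ge3$ and $N\ge3$. We prove that its free energy is an analytic function of the inverse temperature $\beta$ in a truncated complex sector around the positive axis. In particular, there is no phase transition of any order at low temperature, although the model has massless modes there. The result follows from a volume-independent zero-free region for the partition functions of a sequence of tori. We also obtain the analyticity of all local correlations, factorial bounds for the cumulants of the energy, and Cramér-type asymptotics for its large deviation probabilities.

**1. Introduction and main results.** The *spin $O(N)$ model* is the basic lattice model of a ferromagnet with continuous symmetry. For $N=3$ it is the *classical Heisenberg model*. Each site $x$ of a discrete $d$-dimensional torus $\Lambda$ carries a unit vector $\sigma_x\in\mathbb R^N$. The energy and the partition function are

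$$\mathcal H_\Lambda(\sigma):=\frac12\sum_{\{x,x'\}}|\sigma_x-\sigma_{x'}|^2,\qquad Z_\Lambda(\beta):=\int e^{-\beta\mathcal H_\Lambda(\sigma)}\prod_{x\in\Lambda}d\sigma_x,\tag{1.1}$$

where the sum runs over nearest-neighbour bonds and $d\sigma_x$ is the surface measure. For real $\beta$ the thermodynamic limit

$$f(\beta):=\lim_{|\Lambda|\to\infty}|\Lambda|^{-1}\log Z_\Lambda(\beta)\tag{1.2}$$

exists and is convex [see Simon (1993)]. We call it the *free energy*. Its singularities are the thermodynamic phase transitions of the model.

For $d\ge3$ and large $\beta$ there is long-range order, by the theorem of Fröhlich, Simon and Spencer (1976). One expects no further transition inside the ordered phase. The purpose of this paper is to prove this for large $\beta$, in the strong form that $f$ is analytic.

For scalar spins, analyticity at low temperature goes together with exponential clustering of the pure phases [see, e.g., Bricmont, Lebowitz and Pfister (1980)]. For vector spins, analyticity is known in several regimes with exponential decay: at high temperature, in a nonzero magnetic field when a Lee–Yang theorem holds [Fröhlich and Rodriguez (2012)], and in the disordered phase for $N=2$ [D'Alimonte and Lammers (2026)]. These arguments do not apply in the ordered phase, where spin waves force power-law correlations.

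In the ordered phase, low-temperature series for correlations were shown to be asymptotic by Bricmont, Fontaine, Lebowitz, Lieb and Spencer (1981) for $N=2$ and by Giuliani and Ott (2025) for $N\ge3$. An asymptotic series gives no regularity at a fixed positive temperature. The closest earlier work is the multiscale analysis of Balaban (1995, 1998) and Balaban and O'Carroll (1999). It constructs the renormalization group flow of $N$-vector models at large real $\beta$ and determines the decay of their correlations. To our knowledge, neither a zero-free region in $\beta$ nor the analyticity of $f$ has been obtained from it or by any other method. Analyticity in a massless system is known for the dipole gas [Gawędzki and Kupiainen (1983), Brydges and Yau (1990)]. That model is a gradient perturbation of a Gaussian field, which the $O(N)$ model with $N\ge3$ is not.

Our main result is the following.

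THEOREM 1. *Let $d\ge3$ and $N\ge3$. There are constants $\beta_0,\vartheta,C_0>0$ and integers $L_0,L\ge2$, depending only on $d$ and $N$, with the following property. Let $\Lambda_n$ be the torus of side $L_0L^n$. For all $n\ge0$, all real $\beta\ge\beta_0$ and all complex $\zeta$ with $|\zeta|<\vartheta\beta$,*

$$Z_{\Lambda_n}(\beta+\zeta)\ne0\qquad\text{and}\qquad\left|\log\frac{Z_{\Lambda_n}(\beta+\zeta)}{Z_{\Lambda_n}(\beta)}\right|\le C_0|\Lambda_n|.\tag{1.3}$$

*The free energy extends to a holomorphic function on*

$$D:=\{\beta+\zeta:\ \beta\ge\beta_0,\ |\zeta|<\vartheta\beta\},$$

*and $|\Lambda_n|^{-1}\log Z_{\Lambda_n}\to f$ locally uniformly on $D$.*

By (1.3), the normalized expectation $\mathsf E_{n,\beta}$ associated with (1.1) on $\Lambda_n$ is defined for every $\beta\in D$.

THEOREM 2. *For every continuous function $F$ of finitely many spins, $\mathsf E_{n,\beta}F$ converges, locally uniformly on $D$, to a bounded holomorphic function of $\beta$.*

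For the last result, let $\Gamma_k$ denote the $k$th cumulant under $\mathsf E_{n,\beta}$. Let $F_n$ be the distribution function of $\mathcal H_{\Lambda_n}$ standardized to mean 0 and variance 1, and let $\Phi$ be the standard normal distribution function.

THEOREM 3. *Let $\beta\ge\beta_0$. For all $k\ge1$,*

$$|\Gamma_k(\mathcal H_{\Lambda_n})|\le C_0\,k!\,(\vartheta\beta)^{-k}|\Lambda_n|,\qquad\frac{\Gamma_k(\mathcal H_{\Lambda_n})}{|\Lambda_n|}\longrightarrow(-1)^kf^{(k)}(\beta),\tag{1.4}$$

*and $f''(\beta)>0$. Moreover, $\sup_x|F_n(x)-\Phi(x)|=O(|\Lambda_n|^{-1/2})$. For some $\delta>0$, uniformly in $0\le x\le\delta|\Lambda_n|^{1/2}$,*

$$\left|\log\frac{1-F_n(x)}{1-\Phi(x)}\right|+\left|\log\frac{F_n(-x)}{\Phi(-x)}\right|=O\!\left(\frac{1+x^3}{|\Lambda_n|^{1/2}}\right).\tag{1.5}$$

We make no claim about temperatures near the critical one.

The proof is a renormalization group argument and does not use reflection positivity. We take the Gaussian block-spin transformation from Gawędzki and Kupiainen (1980) and Balaban (1995). The use of polymer activities, with extraction of their constant and quadratic parts, follows Brydges and Yau (1990) and Brydges (2009). Three devices allow us to treat a curved target at complex $\beta$:

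- An auxiliary radial field makes each step a linear change of variables.
- This change of variables is expressed by an exact isometry of finite range, so that a single Gaussian inequality controls all large fields.
- A comparison with a flat target shows that the total drift of the complex coupling is small.

Section 2 contains the Gaussian tools (Lemmas 1 and 2). One renormalization step is constructed in Section 3 (Lemmas 3–6). In Section 4 it is iterated (Lemmas 7–9) and Theorem 1 is proved. Theorems 2 and 3 are derived in Section 5. The Appendix contains the proof of Lemma 1.

**2. Preliminary results on Gaussian block spins and polymers.** The letters $C,c$ denote positive constants depending only on $d$ and $N$, while $C_L$ may also depend on $L$. They may change from line to line. For a large odd integer $M$ put

$$L:=3^{\lceil\sqrt M\rceil}M,\quad p:=M^d,\quad\theta:=L^{-4d},\quad\varepsilon:=L^{-10d},\quad\lambda_0:=L^{(d-2)/2}.\tag{2.1}$$

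As $M\to\infty$, every power of $M$ is smaller than every positive power of $L$, and $e^{-cM}$ is smaller than every negative power of $L$. We fix $M$ so large that all comparisons of this kind made below are valid.

A *block* is a cube of side $M$ centered at a point of $M\mathbb Z^d$. For a union $X$ of blocks, $|X|$ is the number of its blocks, and $X^+$ is $X$ together with all blocks touching it. (For tori, $|\Lambda|$ remains the number of sites.) We write $|\nabla\phi|_X$ for the $\ell^2$ norm of the gradient over the bonds inside $X$. *Covariance* refers to block translations and signed permutations of the coordinates.

Let $\Lambda'$ be a torus whose side is $L$ times smaller than that of $\Lambda$. A site $y\in\Lambda'$ corresponds to the cube $\square_y\subset\Lambda$ of side $L$ centered at $Ly$, and $(Q\phi)_y$ is the mean of $\phi$ over $\square_y$. Blocks of $\Lambda$ are denoted by $b$ and blocks of $\Lambda'$ by $B$. We identify $B$ with $\bigcup_{y\in B}\square_y$, which consists of $L^d$ blocks $b$. An *index* $i$ is a block $b$, a site $y$ or a block $B$. Each index lies in a unique block $B(i)$, and each $B$ contains at most $2L^d$ indices.

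Lemma 1 involves an integer $R=R(d)\ge3$. We denote by $B^*$, $B^{**}$ and $B^\circ$ the cubes of blocks of $\Lambda'$ with center $B$ and radii $R$, $2R$ and $4R$. All tori have at least $10R$ blocks per side, and $L_0:=10RM$. Real linear maps act componentwise on $\mathbb R^N$-valued fields.

LEMMA 1. *There are numbers $\eta=e^{-c_0M}$, with $c_0=c_0(d)>0$, and $\lambda\in[\lambda_0,2\lambda_0]$, and for each level $j\ge0$ there are covariant real linear maps $v_b^{(j)}$, with the following properties. Write $v_b=v_b^{(j)}$ on $\Lambda$ and $v'_B=v_B^{(j+1)}$ on $\Lambda'$. All constants are uniform in $j$, and the operators $H,G,T$ below are covariant with respect to the blocks of $\Lambda'$.*

(i) *The vector $v_b(\phi)$ has at most $CM^d$ components, and*
$$c|\nabla\phi|_{b^+}\le|v_b(\phi)|\le C|\nabla\phi|_{b^+}.$$
*At level $0$ we have $\sum_b|v_b(\phi)|^2=|\nabla\phi|_\Lambda^2$.*

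(ii) *There is an operator $H$ from fields on $\Lambda'$ to fields on $\Lambda$, with $H1=1$ and $\|H\|\le C_L$, and a symmetric operator $G$ on fields on $\Lambda$, with $c\le G\le CL$. The values of $H\psi$ and $Gw$ in $B$ depend only on $\psi$ and $w$ in $B^+$. For parallel bonds $e,e'$ of $\Lambda$ in $B^+$,*

$$\begin{aligned}|\nabla H\psi(e)|&\le M^CL^{-1}|\nabla\psi|_{B^*},\\|\nabla H\psi(e)-\nabla H\psi(e')|&\le M^CL^{-3/2}|e-e'|^{1/2}|\nabla\psi|_{B^*}.\end{aligned}\tag{2.2}$$

(iii) *There is a function $g$ on $\mathbb Z^d$, invariant under signed permutations and bounded by $C$, such that $|G^2(x,x')-g(x-x')|\le C/L$ for $|x-x'|\le L$.*

(iv) *There is a linear isometry $T$ from the space of all vectors $\omega=((v'_B)_B,w)$, with arbitrary entries $v'_B$, into a space of vectors $z=(z_i)_i$. The component $z_i$ depends only on $\omega$ in $B(i)^*$, and $z_B$ has at most $C(LM)^d$ components. The matrix block of $T$ from $v'_B$ to $z_b$ has norm at most $M^CL^{-d/2}$. If $v'_B=v'_B(\lambda\psi)$ for all $B$ and $\xi=H\psi+Gw$, then*

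$$z_b=v_b(\xi),\qquad z_y=\lambda_0(\psi_y-(Q\xi)_y),\qquad|z_B|\le C\eta^2|\omega|_{B^*}.\tag{2.3}$$

Large fields will be measured by the weights

$$W_P(z):=\exp\{-\tfrac12|z|\min(|z|,P)\}.$$

The function $\log W_P$ is $P$-Lipschitz, and $W_P(z_1)W_P(z_2)\le W_P((z_1,z_2))$. For $|t-1|\le1/4$ one checks directly that

$$\begin{gathered}W_P(tz)\le e^{C|t-1|P^2}W_{P/2}(z),\qquad e^{-t|z|^2/2}\le e^{C|t-1|P^2}W_P(z),\\ e^{P(|z|-P)_+/4}\,W_P(z)\le W_{P/2}(z).\end{gathered}\tag{2.4}$$

Put $p_b:=p$, $p_y:=L^{1/2}$ and $p_B:=L^d$. For a union $U$ of blocks of $\Lambda'$, let $d_\tau w_U$ be Lebesgue measure for the variables $w$ in $U$, multiplied by $(\tau/2\pi)^{1/2}$ for each real coordinate.

LEMMA 2. *Fix a constant $\gamma=\gamma(d,N)\in(0,1]$. Let $|\tau-1|<3\theta$, let $|h|\le1$, and let $\mathcal J$ be a set of indices with $B(i)^*\subseteq U$ for all $i\in\mathcal J$. Then, with $z=T\omega$ and for all $(v'_B)$,*

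$$\int e^{h\cdot w}\,e^{-\frac{\Re\tau}2(|\omega|_U^2-|z|_{\mathcal J}^2)}\prod_{i\in\mathcal J}W_{\gamma p_i}(z_i)\,|d_\tau w_U|\le C^{|U|}\prod_{B\subseteq U}W_{8p}(v'_B).\tag{2.5}$$

PROOF. Rescale $\omega$ by $(\Re\tau)^{1/2}$. By (2.1) and (2.4), it suffices to treat $\tau=1$ and $|h|\le2$, with thresholds $P_i=\gamma p_i/2$ on the left and $16p$ on the right.

Let $D_i$ be the dimension of $z_i$ and $V_i$ the volume of the unit ball in this dimension. Define

$$\nu_i(du):=\delta_0(du)+e^{1/2}V_i^{-1}e^{-P_i(|u|-1)/2}\mathbf 1_{\{|u|\ge P_i-1\}}\,du.$$

Then

$$W_{P_i}(z)\le\int e^{-|z-u|^2/2}\nu_i(du),\qquad\int e^{P_i|u|/4}\nu_i(du)\le1+e^{-P_i^2/8}.\tag{2.6}$$

For the first inequality use the atom when $|z|\le P_i$, and the ball $|u-z|\le1$ otherwise. The second follows in polar coordinates, because $D_i\log P_i=o(P_i^2)$.

Fix $u=(u_i)_{i\in\mathcal J}$. The vector $T^*u$ is supported in $U$ and $|T^*u|\le|u|$. Therefore

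$$|\omega|_U^2-|z|_{\mathcal J}^2+|z-u|_{\mathcal J}^2\ge|\omega-T^*u|_U^2.$$

Let $u'_B$ be the $v'_B$-component of $T^*u$. The Gaussian integral over $w$ is at most

$$e^{2+2|u|}\prod_{B\subseteq U}e^{-|v'_B-u'_B|^2/2}\le e^{2+2|u|}\prod_{B\subseteq U}W_{16p}(v'_B)\,e^{16p|u'_B|}.$$

By Lemma 1(iv),

$$\sum_B|u'_B|\le M^CL^{-d/2}\sum_b|u_b|+C\sum_y|u_y|+C\sum_B|u_B|.$$

Hence $2|u|+16p\sum_B|u'_B|\le\sum_iP_i|u_i|/4$. Integration in $u$ with the help of (2.6) completes the proof. $\square$

We next describe the densities on which the renormalization acts. Let $\Sigma_r\subset\mathbb R^N$ be the sphere of radius $r$, and let $\Sigma_\infty$ be a hyperplane through the origin. In both cases $\pi$ denotes the nearest-point projection. We always assume $r_*\le r\le\infty$, where $r_*$ is large depending on $L$.

A *polymer* is a nonempty connected union of blocks, touching blocks being adjacent. An *activity* $K$ assigns to each polymer $X$ a measurable complex function $K(X,\phi)$ of $\phi\in\Sigma_r^{X^+}$. We require $K$ to be covariant, and invariant under the isometries of $\Sigma_r$. Put

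$$\rho(\tau,K;\phi):=\sum_{\{X_l\}}\prod_lK(X_l,\phi)\prod_{b\not\subseteq\bigcup_lX_l}e^{-\tau|v_b(\phi)|^2/2},\tag{2.7}$$

where the sum runs over all sets of pairwise disjoint polymers, including the empty set. For a fixed block $b_0$ define

$$\|K\|_{P,A}:=\sum_{X\supseteq b_0}A^{|X|}\sup_\phi\frac{|K(X,\phi)|}{\prod_{b\subseteq X}W_P(v_b(\phi))}.$$

We abbreviate $\|\cdot\|_-:=\|\cdot\|_{p/2,4}$, $\|\cdot\|:=\|\cdot\|_{p,8}$ and $\|\cdot\|_+:=\|\cdot\|_{2p,16}$.

By Lemma 1(i), at level 0 and with $r=\sqrt\beta$, the integral of $\rho(\tau,0;\cdot)$ equals $r^{(N-1)|\Lambda|}Z_\Lambda(\tau\beta)$.

**3. One renormalization step.** Up to and including Lemma 5 we assume $|\tau-1|<3\theta$ and $\|K\|_-\le L^{1/10}\varepsilon$.

Let $r<\infty$. We introduce a real field $s$ on $\Lambda$ and a $\Sigma_r$-valued field $\psi$ on $\Lambda'$. Let $\chi$ be the odd function with $\chi(s)=s$ on $[0,r/4]$ and $\chi(s)=r/2-r^2/(16s)$ for $s\ge r/4$. The formula

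$$\xi_x:=(r+\chi(s_x))\,\phi_x/r$$

maps $\Sigma_r\times\mathbb R$ bijectively onto the shell $r/2<|\xi_x|<3r/2$. We have $d\phi_x\,ds_x=J_x\,d\xi_x$, where

$$J_x=(r/|\xi_x|)^{N-1}/\chi'(s_x)\le C(1+s_x^2/r^2).$$

Regarding $\phi$ and $s$ as functions of $\xi$, define

$$\begin{aligned}F_X&:=K(X,\phi)\prod_{b\subseteq X}e^{-\tau|v_b(s)|^2/2},\qquad F_b:=e^{-\tau(|v_b(\phi)|^2+|v_b(s)|^2)/2},\qquad F_B:=1,\\F_y&:=\exp\Big\{-\frac{\tau\lambda_0^2}2\big(|\psi_y-\pi((Q\xi)_y)|^2+(Qs)_y^2\big)\Big\}\prod_{x\in\square_y}J_x\,e^{-\tau s_x^2/(2\sqrt r)}.\end{aligned}\tag{3.1}$$

A factor is set to zero where it is undefined. For $r=\infty$, let $\phi$ and $s$ be the tangential and normal coordinates of $\xi$, and omit the last product in $F_y$.

For $r<\infty$, passing from (2.7) to these factors amounts to inserting two integrals which do not depend on $\phi$. The integral over each $\psi_y$ is $(2\pi/\tau\lambda_0^2)^{(N-1)/2}(1+o(1))$ as $r\to\infty$. The integral over $s$ is Gaussian, and its quadratic form lies between $cL^{-2}$ and $C$ by the Poincaré inequality. Thus, up to a factor $\exp\{|\Lambda|a(\tau)\}$ with $a$ holomorphic and $|a|\le C_L$, the integral of $\rho(\tau,K;\cdot)$ is

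$$\iint\sum_{\{X_l\}}\prod_lF_{X_l}\prod_{b\not\subseteq\bigcup_lX_l}F_b\ \prod_yF_y\ \prod_BF_B\ d\xi\,d\psi.\tag{3.2}$$

Substitute $\xi=H\psi+Gw$, which has a constant Jacobian. Put $\omega=(v'(\lambda\psi),w)$ and $z=T\omega$. For each index write

$$F_i=e^{-\tau|z_i|^2/2}+f_i.$$

We expand (3.2) in terms of *defects*. A defect $\mathsf d$ has a set of indices, a factor $f_{\mathsf d}$ and a support $\bar{\mathsf d}\subseteq\Lambda'$. There are three kinds.

- An index $i$. Its index set is $\{i\}$, its factor is $f_i$ and its support is $B(i)^\circ$.
- A polymer $X$ with $|X|>M$. Its indices are its blocks, its factor is $F_X$ and its support is $\bigcup_{b\subseteq X}B(b)^\circ$.
- A pair $(X,b)$ with $|X|\le M$ and $b\subseteq X$, called a *small* defect. Its indices are the blocks of $X$, its factor is $F_X/|X|$ and its support is $B(b)^\circ$.

A *family* $\mathcal D$ is a set of defects with disjoint index sets. It is *connected* if the intersection graph of the supports is connected. We write $|z|_{\mathcal D}^2$ for the sum of $|z_i|^2$ over the indices of its members.

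Since $T$ is an isometry, the integrand of (3.2) equals

$$\sum_{\mathcal D}e^{-\tau(|\omega|^2-|z|_{\mathcal D}^2)/2}\prod_{\mathsf d\in\mathcal D}f_{\mathsf d}.$$

The integral over $w$ factorizes over the connected components of $\mathcal D$. The result is $\rho(\tau,\tilde K;\lambda\psi)$ at level $j+1$, where

$$\tilde K(U,\lambda\psi):=\sum_{\mathcal D}\int e^{-\tau(|\omega|_U^2-|z|_{\mathcal D}^2)/2}\prod_{\mathsf d\in\mathcal D}f_{\mathsf d}\ d_\tau w_U\tag{3.3}$$

and the sum runs over the connected families whose supports have union $U$. The bounds below justify these manipulations. Formula (3.3) defines an activity on $\Lambda'$ with target $\Sigma_{\lambda r}$, also for $r=\infty$.

Put $m_B:=\max\{|z_i|:B(i)\subseteq B^{**}\}$. Define

$$E_b:=e^{\eta m_{B(b)}},\qquad E_B:=e^{\eta m_B},\qquad E_y:=\exp\Big\{\eta m_{B(y)}+\sum_{b\subseteq\square_y}(|z_b|-p)_+\Big\},$$

and

$$\epsilon_X:=2^{|X|}\sup_\phi\frac{|K(X,\phi)|}{\prod_{b\subseteq X}W_{p/2}(v_b(\phi))},\qquad\text{so that}\qquad\sum_{X\supseteq b}2^{|X|}\epsilon_X=\|K\|_-.$$

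LEMMA 3. *For a constant $\gamma=\gamma(d,N)>0$,*

$$|f_i|\le\eta\,W_{\gamma p_i}(z_i)E_i,\qquad|F_X|\le\epsilon_X\prod_{b\subseteq X}W_{\gamma p}(z_b)E_b.\tag{3.4}$$

PROOF. Since $\omega=T^*z$, (2.3) gives $|z_B|\le L^C\eta^2m_B$. Hence $W_{p_B}(z_B)\ge e^{-\eta m_B/2}$ and $|f_B|\le|z_B|^2\le\eta e^{\eta m_B/2}$. This settles the indices $B$.

For $F_X$ it suffices to show, for each $b$, that

$$W_{p/2}(v_b(\phi))\,e^{-\Re\tau|v_b(s)|^2/2}\le2W_{\gamma p}(z_b)E_b.\tag{3.5}$$

By (2.4), the left side is at most $\frac32W_{p/2}((v_b(\phi),v_b(s)))$.

If $r=\infty$, then $|v_b(\phi)|^2+|v_b(s)|^2=|z_b|^2$ and $f_b=f_y=0$, and we are done. Let $r<\infty$, and consider the indices $b,y$ in a block $B$.

Suppose first that $m_B\le r^{1/10}$. By (2.3) and Lemma 1(i), the values of $\xi$ and $\psi$ in $B^+$ lie within $C_Lr^{1/10}$ of one point of $\Sigma_r$. Hence $\phi$ and $s$ differ by at most $C_Lr^{-4/5}$ from the tangential and normal coordinates of $\xi$ at that point. The same holds for the projection of $Q\xi$. Also $s_x^2/\sqrt r\le C_Lr^{-3/10}$. Consequently, up to errors at most $C_Lr^{-3/10}$,

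$$|v_b(\phi)|^2+|v_b(s)|^2=|z_b|^2,\qquad F_i\,e^{\tau|z_i|^2/2}=1.$$

This gives (3.4) and (3.5) for large $r$.

Suppose now that $m_B>r^{1/10}$. Any constant $C_L$ is then at most $\eta e^{\eta m_B}$, so we may ignore such constants. From $|\nabla\xi|\le\frac32|\nabla\phi|+|\nabla s|$ and Lemma 1(i) we get $|z_b|\le C(|v_b(\phi)|+|v_b(s)|)$. Thus $|F_b|$ and the left side of (3.5) are at most $C_Le^{-cp|z_b|}$, as required.

It remains to bound $F_y$. If $|s_x|>r/4$ for some $x\in\square_y$, then $|F_y|\le C_L\exp\{-cr^{3/2}\}$. This suffices, because $|z_y|\le3\lambda_0r$ wherever $F_y\ne0$. Otherwise $|\xi_x|=r+s_x$ on $\square_y$, and so

$$|(Q\xi)_y-\pi((Q\xi)_y)|\le|(Qs)_y|+L^{-d}\sum_{x\in\square_y}|\xi_x-(Q\xi)_y|.$$

The $\ell^1$ Poincaré inequality now yields

$$|z_y|\le\lambda_0|\psi_y-\pi((Q\xi)_y)|+\lambda_0|(Qs)_y|+C(M/L)^{d/2}\sum_{b\subseteq\square_y}|z_b|.$$

Therefore $|F_y|\le C_L\exp\{-L^{1/2}|z_y|+\sum_{b\subseteq\square_y}|z_b|\}$, which finishes the proof. $\square$

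Let $\epsilon_{\mathsf d}$ equal $\eta$, $\epsilon_X$ or $\epsilon_X/|X|$, according to the kind of defect. For a family $\mathcal D$ in (3.3), let $\mathcal J$ consist of all indices in the cubes $B(i)^{**}$, where $i$ runs through the indices of $\mathcal D$. Then $\mathcal J$ satisfies the hypothesis of Lemma 2. The product of all the $E_i$ occurring in the bounds for $\mathcal D$ is at most

$$C^{|U|}\exp\Big\{2\sum_{i\in\mathcal J}(|z_i|-p_i)_+\Big\}.$$

The indices of $\mathcal J$ which do not belong to $\mathcal D$ carry Gaussian factors. By (2.4) and (3.4), the modulus of the integrand in (3.3) is therefore at most

$$C^{|U|}\Big(\prod_{\mathsf d\in\mathcal D}\epsilon_{\mathsf d}\Big)e^{-\frac{\Re\tau}2(|\omega|_U^2-|z|_{\mathcal J}^2)}\prod_{i\in\mathcal J}W_{\gamma p_i/2}(z_i).\tag{3.6}$$

By Lemma 2, the integral of this modulus, even with an extra factor $e^{h\cdot w}$ where $|h|\le1$, is at most

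$$C^{|U|}\prod_{\mathsf d\in\mathcal D}\epsilon_{\mathsf d}\prod_{B\subseteq U}W_{8p}(v'_B).\tag{3.7}$$

Let $\tilde K_1$ be the contribution to (3.3) of the families consisting of one small defect.

LEMMA 4. *We have $\|\tilde K-\tilde K_1\|_{4p,32}\le\varepsilon/L$.*

PROOF. We use the usual tree estimate. Suppose that nonnegative weights $x_{\mathsf d}$ satisfy

$$a:=\sup_B\sum_{\bar{\mathsf d}\supseteq B}x_{\mathsf d}\,e^{|\bar{\mathsf d}|}\le1.$$

Then the sum of $\prod x_{\mathsf d}$ over connected families with at least $l$ members, whose support contains a given block, is at most $a^l$. Indeed, induction on the depth of a rooted spanning tree gives the bound 1 for the weights $x_{\mathsf d}/a$.

Take $x_{\mathsf d}=(32C)^{|\bar{\mathsf d}|}\epsilon_{\mathsf d}$, with $C$ from (3.7). A polymer $X$ meets at most $C(1+|X|/L)$ blocks of $\Lambda'$. For the corresponding defects we thus have $x_{\mathsf d}e^{|\bar{\mathsf d}|}\le C(3/2)^{|X|}\epsilon_{\mathsf d}$. It follows that

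$$a\le CL^d(\eta+\|K\|_-)\le L^{d+1}\varepsilon.$$

Families with at least two members contribute at most $L^{2d+2}\varepsilon^2$. Single indices contribute at most $CL^d\eta$, and single polymers with $|X|>M$ at most $CL^d(3/4)^M$. The assertion follows from (2.1). $\square$

We turn to the linear term $\tilde K_1$. For $|X|\le M$ let

$$\hat F_X(\xi):=F_X\prod_{b\subseteq X}e^{\tau|v_b(\xi)|^2/2}.$$

This depends only on $\xi$ in $X^+$. Let $C_X\ge c$ be the restriction of $G^2$ to $X^+$. Let $\mu_X$ be the normalized complex Gaussian measure with density proportional to $\exp\{-\frac\tau2\zeta\cdot C_X^{-1}\zeta\}$, and put

$$A_X(m):=\int\hat F_X(m+\zeta)\,\mu_X(d\zeta).$$

Write $\sum_X^b$ for the sum over $X\supseteq b$, $|X|\le M$, with weights $1/|X|$. Then $\tilde K_1$ vanishes except on the cubes $B^\circ$, and

$$\tilde K_1(B^\circ,\lambda\psi)=e^{-\tau|v'|_{B^\circ}^2/2}\sum_{b\subseteq B}\sum\nolimits_X^bA_X(H\psi).\tag{3.8}$$

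Fix $o\in\Sigma_r$, and let $x_b$ be the center of $b$. For a $d$-tuple $a$ of tangent vectors at $o$, put $u_a(x):=\sum_\mu(x-x_b)_\mu a_\mu$ and

$$q_b(a):=\sum\nolimits_X^b\int\hat F_X(o+\zeta)\big[\tau^2(u_a\cdot C_X^{-1}\zeta)^2-\tau\,u_a\cdot C_X^{-1}u_a\big]\mu_X(d\zeta).\tag{3.9}$$

This is the second derivative of $\sum_X^bA_X$ at $o$ in the direction $u_a$. With a unit tangent vector $a_1$, define

$$\Theta_0(K):=L^{-d}\sum_{b\subseteq B}\sum\nolimits_X^bA_X(o),\qquad\Theta_2(K):=L^{-d}\sum_{b\subseteq B}q_b((a_1,0,\ldots,0)).$$

These functionals are linear in $K$ and holomorphic in $\tau$. By symmetry they do not depend on $o$, $a_1$ or $B$.

LEMMA 5. *We have $|\Theta_0(K)|+|\Theta_2(K)|\le M^C\|K\|_-$ and*

$$\|\tilde K_1\|_{4p,32}\le M^C\big(L^{-1/2}\|K\|_-+L^d|\Theta_0(K)|+|\Theta_2(K)|\big).\tag{3.10}$$

PROOF. If $|v'_{B'}|>8p$ for some $B'\subseteq B^\circ$, then $W_{8p}(v'_{B'})\le e^{-p^2}W_{4p}(v'_{B'})$. In that case (3.7) already gives the required bound on (3.8).

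Assume therefore that $|v'_{B'}|\le8p$ for all $B'\subseteq B^\circ$. Then $|\nabla\psi|_{B^\circ}\le M^C/\lambda_0$, and the prefactor in (3.8) is at most $C\prod W_{4p}(v'_{B'})$.

By Lemma 1(iii), each coordinate of $Gw$ is a linear form in $w$ of norm at most $C$. Applying (3.7) with $h$ a small multiple of such a form, we obtain

$$\int|\hat F_X(m+\zeta)|\,e^{c|\zeta|_\infty}\,|\mu_X|(d\zeta)\le M^C\epsilon_X,\qquad|\zeta|_\infty:=\max_x|\zeta_x|.\tag{3.11}$$

This holds for $m=H\psi$, and in particular for $m=o$. It proves the bounds on $\Theta_0$ and $\Theta_2$.

Fix $b\subseteq B$, and take $m=H\psi$ and $o=\pi(m_{x_b})$. On $X^+$ the values of $m$ are bounded affine combinations of points of $\Sigma_r$ within distance $C_L$ of $o$. Hence $m=o+u$ up to an error $C_L/r$, where $u$ is tangent at $o$ and $u(x_b)=0$. By (2.2), there is $a=a(b)$ such that

$$|a|\le M^CL^{-d/2},\qquad|u-u_a|\le M^CL^{-(d+1)/2}\quad\text{on }X^+.\tag{3.12}$$

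By (3.11), in $A_X(m)$, $A_X(o)$ and (3.9) we may restrict the argument of $\hat F_X$ to the set $|\xi-o|_\infty\le M$. The cost is at most $e^{-cM}\epsilon_X$. On this set, moving the mean from $o$ to $o+u$ multiplies the Gaussian density by

$$\exp\{\tau u\cdot C_X^{-1}\zeta-\tfrac\tau2u\cdot C_X^{-1}u\},\qquad\zeta=\xi-o.$$

Expand this factor to second order in $u$. The remainder is at most $M^CL^{-3d/2}$. The linear term integrates to zero, since $\hat F_X$ is invariant under the isometry that fixes $o$ and reverses all tangent vectors. Using (3.12) in the quadratic term, we find

$$\Big|\sum\nolimits_X^b\big(A_X(m)-A_X(o)\big)-\tfrac12q_b(a)\Big|\le M^CL^{-d-1/2}\|K\|_-.\tag{3.13}$$

In the restricted integral (3.9), replace $C_X$ by the matrix $(g(x-x'))$, both in the bracket and in $\mu_X$. By Lemma 1(iii), this changes $q_b(a)$ by at most $M^CL^{-1}\|K\|_-|a|^2$. The resulting quadratic form does not depend on $b$. It is invariant under $O(N-1)$ and under signed permutations of $a_1,\ldots,a_d$, and is thus a multiple of $|a|^2$. Comparing with the definition of $\Theta_2$, we get

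$$|q_b(a)-\Theta_2(K)|a|^2|\le M^CL^{-1}\|K\|_-|a|^2.$$

Summation of (3.13) over the $L^d$ blocks $b\subseteq B$ proves (3.10). $\square$

The complete step is obtained by first removing $\Theta_0$ and $\Theta_2$.

LEMMA 6. *Let $t$ be real with $|t-1|\le\theta$, and put $r'=t\lambda r$. On the set $|\tau-1|<\theta$, $\|K\|<\varepsilon$ there is a holomorphic map $\mathcal R_r:(\tau,K)\mapsto(\tau',K')$, where $K'$ is an activity of level $j+1$ with target $\Sigma_{r'}$, such that*

$$|t^2\tau'-\tau|\le M^C\varepsilon,\qquad\|K'\|_+\le L^{-1/3}\varepsilon.\tag{3.14}$$

*For $r<\infty$ there is a holomorphic function $\mathsf f$ with $|\mathsf f|\le C_L$ and*

$$\int\rho(\tau,K;\phi)\,d\phi=e^{|\Lambda|\mathsf f(\tau,K)}\int\rho(\tau',K';\phi')\,d\phi'.\tag{3.15}$$

PROOF. Let $I^0$ and $I^1$ be the activities supported on single blocks with

$$I^0(b)=e^{-\tau|v_b|^2/2},\qquad I^1(b)=\tfrac12|v_b|^2I^0(b).$$

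Their norms $\|\cdot\|_-$ are at most $M^C$. For $r=\infty$ the corresponding functions $\hat F_b$ are $1$ and $\frac12|v_b(\pi\xi)|^2$. Hence

$$\Theta_0(I^0)=1,\qquad\Theta_2(I^0)=0,\qquad|\Theta_0(I^1)|\le M^C,\qquad\Theta_2(I^1)\ge cM^d.$$

For large finite $r$ these values change by at most $1/L$, by the truncation following (3.11). The equations

$$\Theta_l(K-\alpha I^0+\delta I^1)=0,\qquad l=0,2,\tag{3.16}$$

therefore have a unique solution. It is linear in $K$, holomorphic in $\tau$, and satisfies $|\alpha|+|\delta|\le M^C\|K\|$.

Put $\tau^\sharp:=\tau+\delta$ and $K^\sharp(X):=e^{-\alpha|X|}K(X)$, and add to $K^\sharp(b)$ the term

$$e^{-\alpha}e^{-\tau|v_b|^2/2}-e^{-\tau^\sharp|v_b|^2/2}.$$

Expanding the product in (2.7) shows that

$$\rho(\tau,K;\cdot)=e^{\alpha|\Lambda|/M^d}\rho(\tau^\sharp,K^\sharp;\cdot).$$

By Taylor's formula,

$$\|K^\sharp-(K-\alpha I^0+\delta I^1)\|_-\le M^C\varepsilon^2,\qquad\|K^\sharp\|_-\le M^C\varepsilon.$$

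Together with Cauchy's estimate in $\tau$, this shows that $\Theta_0(K^\sharp)$ and $\Theta_2(K^\sharp)$, formed with $\tau^\sharp$, are at most $M^C\varepsilon^2/\theta$ in modulus.

Now form $\tilde K$ from $(\tau^\sharp,K^\sharp)$. Lemmas 4 and 5 give $\|\tilde K\|_{4p,32}\le L^{-1/3}\varepsilon$. Finally put

$$\tau':=\tau^\sharp/t^2,\qquad K'(U,\phi'):=\tilde K(U,\phi'/t).$$

Then (3.14) follows from (2.4), and (3.15) from the derivation of (3.3). All expressions are holomorphic for fixed fields and are bounded in norm. Hence the map is holomorphic as a map of Banach spaces. $\square$

**4. Comparison with a flat target and proof of Theorem 1.** Lemma 6 keeps $K$ small, but allows $\tau$ to move by $M^C\varepsilon$ at every step. We show that these increments are summable for a suitable choice of the parameters $t$. Fix $n$. Level $j$ lives on the torus $\Lambda_{n-j}$.

For $r=\infty$ the construction of Section 3 takes real data to real data. It also commutes with the dilations

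$$(\tau,K)\mapsto(\kappa^2\tau,K(\kappa\,\cdot)),\qquad\kappa>0.$$

This follows by substituting $w\mapsto w/\kappa$ in the integrals. In (3.16), $\alpha$ is unchanged and $\delta$ is multiplied by $\kappa^2$.

Start with $K_0^\flat(\tau):=0$. Given $K_j^\flat$, choose the real number $t=t_j$ so that $\mathcal R_\infty(1,K_j^\flat(1))$ has first component 1. Let $K_{j+1}^\flat(\tau)$ be the second component of $\mathcal R_\infty(\tau,K_j^\flat(\tau))$. By induction, $K_j^\flat(\tau)$ is the dilate of $K_j^\flat(1)$ for real $\tau$. The first component therefore equals $\tau$ for real $\tau$, and by holomorphy for all $\tau$. Thus, for $|\tau-1|<\theta$,

$$\mathcal R_\infty(\tau,K_j^\flat(\tau))=(\tau,K_{j+1}^\flat(\tau)),\qquad\|K_j^\flat(\tau)\|_+\le L^{-1/3}\varepsilon.\tag{4.1}$$

From now on we use these values $t_j$ for every $r$.

We need two crude bounds on (3.3). Let $|U|=k$. The number of families is at most $C_L^k$, since disjoint polymers can be encoded by a spanning forest. Moreover, (3.6) and the inequality $|z|_{\mathcal J}\le|\omega|_U$ show that each integrand is at most

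$$C_L^k\,e^{-|\omega|_U}.\tag{4.2}$$

This remains true if a factor $f_B$ is replaced by 1, because $1\le W_{p_B}(z_B)E_B$. Note also that $\int e^{-|w|_U/2}dw_U\le\exp\{C_Lk^2\}$.

LEMMA 7. *The function $K_j^\flat(\tau)(U,\cdot)$ is Lipschitz in the maximum norm, with constant $\exp\{C_L|U|^2\}$.*

PROOF. For $j=0$ there is nothing to prove. Otherwise consider (3.3) for $r=\infty$, where $f_b=f_y=0$. Move $\psi$ with a velocity $\dot\psi$ supported in $U^+$, with $|\dot\psi|_\infty\le1$. At the same time translate $w$ with velocity $-\mathbf 1_UG^{-1}H\dot\psi$. The factors $F_X$ do not change, and $|\dot\omega|_U\le C_Lk$.

The derivative of a factor $f_B$, and the logarithmic derivative of the exponential, are at most $C_Lk|\omega|_U$. The assertion follows from (4.2). $\square$

A flat activity $K$ is transferred to $\Sigma_r$ as follows. If the values of $\phi$ on $X^+$ have diameter at most $r^{1/10}$, let $\bar\phi$ be their mean. Project them orthogonally to the tangent hyperplane at $\pi(\bar\phi)$, and let $(\iota K)(X,\phi)$ be the value of $K(X,\cdot)$ at the projected configuration. Otherwise put $(\iota K)(X,\phi)=0$. This is well defined by the invariance of $K$, and it is an activity.

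The projection moves points by at most $r^{-4/5}$. It therefore changes each weight by a factor at most $4/3$, and

$$\|\iota K\|\le\|\iota K\|_{2p,12}\le\|K\|_+.\tag{4.3}$$

LEMMA 8. *Let $|\tau-1|<\theta$, $r<\infty$ and $(\tau',K')=\mathcal R_r(\tau,\iota K_j^\flat(\tau))$. Then*

$$|\tau'-\tau|+\|K'-\iota K_{j+1}^\flat(\tau)\|\le e(r):=C_L\exp\{-c(\log r)^{1/4}\}.\tag{4.4}$$

PROOF. Put $\ell:=(\log r)^{1/4}$. Both activities in (4.4) are bounded in the stronger norm $\|\cdot\|_{2p,12}$. Hence polymers with $|U|>\ell$, and configurations with $|v'_B|>\ell$ for some $B\subseteq U$, contribute at most $Ce^{-c\ell}$.

In the remaining cases the product of the weights is at least $e^{-p\ell^2}$, and there are at most $C^\ell$ polymers containing a given block. So it suffices to bound the pointwise difference by $e^{-c\ell^3}$.

Let $o$ be the projection to $\Sigma_r$ of the mean of $\psi$ over $U^+$. Then $|\psi-o|_\infty\le C_L\ell^2$ on $U^+$. Place the flat target at the tangent hyperplane at $o$, and let $\psi^\flat$ be the projection of $\psi$ to it. We compare the two expressions (3.3) term by term, with the same $w$.

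By (4.2), the region $|w|_U>\ell^3$ contributes at most $\exp\{C_L\ell^2-\ell^3/2\}$ to either expression. On its complement, all relevant values of $\xi$ are within $C_L\ell^3$ of $o$. Hence $\xi,\phi,s,\omega,z$ differ from their flat counterparts by at most $r^{-1/2}$.

The projected configuration at which $\iota K_j^\flat(\tau)(X,\cdot)$ evaluates the flat activity is, up to an isometry, within $r^{-1/2}$ of the flat configuration $\phi$. Since $|X|\le L^d\ell$, Lemma 7 applies with constant $\exp\{C_L\ell^2\}$. The other factors are given explicitly by (3.1). If $\alpha$ and $\delta$ were the same for the two targets, the integrands would thus differ by at most

$$\exp\{C_L\ell^2\}\,r^{-1/3}=\exp\{C_L\ell^2-\ell^4/3\}.$$

The volume of the region of integration is at most $\exp\{C_L\ell^2\}$.

The coefficients of the system (3.16) are sums of at most $C_L$ integrals of the same kind, with constant $\psi$ and with a polynomial in $w$ inserted. The same comparison shows that they differ by at most $e^{-c\ell^3}$ for the two targets. So do the solutions $\alpha,\delta$. This proves the bound on $\tau'-\tau$. It also changes the truncated integrals (3.3) by at most $\exp\{C_L\ell^2-c\ell^3\}$, which completes the proof. $\square$

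LEMMA 9. *Let $r$ be finite and sufficiently large, independently of $n$. Consider level $0$ on $\Lambda_n$. On the set $|\tau-1|<\theta/4$, $\|K\|<\varepsilon/2$, the integral of $\rho(\tau,K;\cdot)$ has a holomorphic logarithm. This logarithm differs from its value at $(1,0)$ by at most $C_L|\Lambda_n|$.*

PROOF. Put $(\tau_0,K_0,r_0)=(\tau,K,r)$ and iterate Lemma 6. Since $d\ge3$, the radii $r_{j+1}=t_j\lambda r_j$ satisfy $r_j\ge2^jr$. Hence $\sum_je(r_j)\le\varepsilon$ for large $r$.

Suppose that $|\tau_i-1|<\theta/3$ for $i\le j$, and put $\Delta_j:=\|K_j-\iota K_j^\flat(\tau_j)\|$. By (3.14) and Cauchy's estimate, on the ball $\|K\|\le\varepsilon/2$ the two components of $\mathcal R_r$ are Lipschitz in $K$, with constants $M^C$ and $2L^{-1/3}$. By (4.1) and (4.3), the map $\tau\mapsto\iota K_{j+1}^\flat(\tau)$ is Lipschitz on $|\tau-1|\le\theta/2$, with constant $2\varepsilon/\theta$. Lemma 8 therefore gives

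$$|\tau_{j+1}-\tau_j|\le M^C\Delta_j+e(r_j)$$

and

$$\Delta_{j+1}\le2L^{-1/3}\Delta_j+e(r_j)+\frac{2\varepsilon}\theta|\tau_{j+1}-\tau_j|\le\frac12\Delta_j+2e(r_j).$$

It follows that $\sum_{i\le j}\Delta_i\le5\varepsilon$ and $|\tau_{j+1}-\tau_0|\le M^C\varepsilon<\theta/12$. By induction, all $n$ steps are defined.

The last torus has $(10R)^d$ blocks. On it, by (2.4),

$$\big|\rho(\tau_n,K_n;\phi)-e^{-\tau_n|v(\phi)|^2/2}\big|\le C\varepsilon\prod_bW_p(v_b(\phi)).$$

Fix one spin by rotation invariance. As $r_n\to\infty$, the integrals of the Gaussian factor and of the product of weights approach the corresponding integrals over the tangent hyperplane. This is uniform in $n$, by Lemma 1(i).

Let $I_0>0$ be the flat integral of $e^{-|v|^2/2}$. The flat integral of $e^{-\tau_n|v|^2/2}$ is $I_0(1+O(\theta M^d))$. For every $u$, the flat integral of $e^{-|v-u|^2/2}$ is at most $I_0$. By (2.6), with threshold $p$, that of $\prod_bW_p(v_b)$ is therefore at most $2I_0$. Consequently,

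$$\int\rho(\tau_n,K_n;\phi)\,d\phi=|\Sigma_{r_n}|\,I_0\,(1+\varrho),\qquad|\varrho|\le\tfrac12.$$

The factor $|\Sigma_{r_n}|I_0$ does not depend on $(\tau,K)$. The lemma now follows from (3.15) and $\sum_j|\Lambda_{n-j}|\le2|\Lambda_n|$. $\square$

PROOF OF THEOREM 1. Apply Lemma 9 with $r=\sqrt\beta$, $K=0$ and $\tau=1+\zeta/\beta$. This gives (1.3) with $\vartheta=\theta/4$. The branches of $\log Z_{\Lambda_n}$ which are real on the real axis agree on overlapping disks. The functions $|\Lambda_n|^{-1}\log Z_{\Lambda_n}$ are thus holomorphic and locally bounded on $D$, uniformly in $n$. They converge on the real axis by (1.2). Vitali's theorem gives the remaining assertions. $\square$

**5. Proofs of Theorems 2 and 3.**

PROOF OF THEOREM 2. We may assume that $F$ is real. By the symmetries of the torus measure, we may also replace $F$ by its average over $O(N)$ and over the signed permutations. Let $F_{(b)}$ be the sum of the translates of $F$ by the sites of $b$. Let $\bar b$ be a cube of blocks centered at $b$ which contains the support of $F_{(b)}$. Define

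$$Z_n(\beta,u):=\int\exp\Big\{-\beta\mathcal H_{\Lambda_n}+u\sum_bF_{(b)}\Big\}\,d\sigma.$$

Expand $\prod_b(1+(e^{uF_{(b)}}-1))$. For real $\beta\ge\beta_0$ and $\phi=\sqrt\beta\,\sigma$, the integrand of $Z_n(\tau\beta,u)$ becomes $\rho(\tau,K;\phi)$ with

$$K(X)=\prod_{b\subseteq X}e^{-\tau|v_b|^2/2}\sum_S\prod_{b\in S}(e^{uF_{(b)}}-1).$$

Here $S$ runs over the sets of blocks whose cubes $\bar b$ have a connected intersection graph and union $X$.

By (2.4) and the tree estimate in the proof of Lemma 4, $\|K\|<\varepsilon/2$ for $|u|<u_0$, where $u_0>0$ does not depend on $n$ or $\beta$. By Lemma 9, the functions

$$|\Lambda_n|^{-1}\log\big(Z_n(\tau\beta,u)/Z_n(\beta,0)\big)$$

are holomorphic and bounded by $C_L$ for $|\tau-1|<\vartheta$, $|u|<u_0$. For real $\tau$ and $u$ they converge, since the pressure of a continuous finite-range interaction exists [see Simon (1993)]. By Vitali's theorem they converge locally uniformly, and so do their derivatives. The derivative in $u$ at $u=0$ is $\mathsf E_{n,\tau\beta}F$, and it is bounded by $C_L/u_0$. $\square$

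PROOF OF THEOREM 3. The logarithm in (1.3) is $\log\mathsf E_{n,\beta}\exp\{-\zeta\mathcal H_{\Lambda_n}\}$. Hence (1.4) follows from Cauchy's estimates and Theorem 1.

Choose a set $S$ of at least $c|\Lambda_n|$ pairwise nonadjacent sites. Let $h_x$ be the sum of the spins adjacent to $x$. Given the spins outside $S$, the energy is a constant minus the sum of the independent variables $\sigma_x\cdot h_x$, $x\in S$. The conditional density of any single spin is bounded below by a positive constant depending on $\beta$. The conditional variance of $\sigma_x\cdot h_x$ is therefore at least $c_\beta|h_x|^2$. For the same reason $\mathsf E_{n,\beta}|h_x|^2\ge c_\beta$. Thus $\Gamma_2(\mathcal H_{\Lambda_n})\ge c'_\beta|\Lambda_n|$ and $f''(\beta)>0$.

It follows that the standardized energy satisfies $|\Gamma_k|\le k!\,A/\Delta^{k-2}$ for $k\ge3$, where $A$ does not depend on $n$ and $\Delta$ is a constant multiple of $|\Lambda_n|^{1/2}$. We use the lemma of Statulevičius (1966) [see also Saulis and Statulevičius (1991)]. For a standardized variable obeying this cumulant bound, it gives Kolmogorov distance $O(1/\Delta)$ from $\Phi$. It also gives, for $0\le x\le c_A\Delta$, that both tail ratios in (1.5) equal

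$$\exp\{O(x^3/\Delta)\}\big(1+O((1+x)/\Delta)\big),$$

with constants depending only on $A$. This proves the theorem. $\square$

## APPENDIX

We prove Lemma 1 on $\mathbb Z^d$. The final operators are periodic and of finite range, so their identities and bounds pass to the tori. A *form* is a function on the positively oriented bonds.

*Interpolation.* Let $\mathsf m_\mu$ be the centered moving average of length $L$ in direction $\mu$, and let $\mathsf m=\prod_\mu\mathsf m_\mu$. Let $\mathsf r$ restrict a field to the sites $Ly$, and a form to the middle bonds of the segments $[Ly,L(y+e_\mu)]$. Then $Q=\mathsf r\mathsf m$. With $P:=L^d\mathsf r\mathsf m^4\mathsf r^*$, define

$$(Q_1a)_\mu:=L\,\mathsf r\mathsf m\mathsf m_\mu a_\mu,\qquad S:=L^d\mathsf m^3\mathsf r^*P^{-1},\qquad(S_1a)_\mu:=L^{d-1}\mathsf m^2\prod_{\nu\ne\mu}\mathsf m_\nu\,\mathsf r^*P^{-1}a_\mu.$$

Using $\nabla_\mu\mathsf m_\mu\mathsf r^*=L^{-1}\mathsf r^*\nabla_\mu$, one finds

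$$\nabla Q=Q_1\nabla,\qquad\nabla S=S_1\nabla,\qquad QS=I,\qquad Q_1S_1=I.\tag{A.1}$$

A coarse momentum $k'\in[-\pi,\pi]^d$ is coupled only to the fine momenta $k=(k'+2\pi l)/L$, where $l\in\mathbb Z^d$ and $|l|_\infty<L/2$. The symbol $q$ of $\mathsf m$ satisfies

$$|q(k)|\le C\prod_\mu(1+|l_\mu|)^{-1},\qquad\sum_lq(k)^2=1,\qquad q(k'/L)\ge c.\tag{A.2}$$

The convolution $P$ has bounded range and symbol $\sum_lq(k)^4\in[c,1]$. Hence $P^{-1}$ exists and decays exponentially, uniformly in $L$.

*The exact flow.* Consider real symmetric operators $\mathcal A$ on forms which commute with all lattice symmetries and satisfy

$$\frac1{8d}\le\mathcal A\le C_1,\qquad\hat{\mathcal A}(0)=I,\qquad|\mathcal A(e,e')|\le C_2e^{-\gamma_0|e-e'|}.\tag{A.3}$$

Define $\mathcal A'$ on coarse forms by

$$\lambda_0^2\langle a,\mathcal A'a\rangle:=\min_\zeta\big\{\langle S_1a+\nabla\zeta,\mathcal A(S_1a+\nabla\zeta)\rangle+\lambda_0^2|Q\zeta|^2\big\}.\tag{A.4}$$

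The minimizer is $\zeta=Ya$, where

$$\Gamma:=(\nabla^*\mathcal A\nabla+\lambda_0^2Q^*Q)^{-1},\qquad Y:=-\Gamma\nabla^*\mathcal AS_1.$$

We claim that $\mathcal A'$ again satisfies (A.3), if $C_1,\gamma_0,C_2$ are chosen in this order, depending only on $d$, and $L$ is large.

For constant $a$ we have $S_1a=a/L$, and the minimizer per period cell is $\zeta=0$. So $\hat{\mathcal A}'(0)=I$. By (A.2) and (A.3),

$$\sum_lq(k)^2\,\|\hat{\mathcal A}(k)^{\pm1}\|\le1+O(L^{-1}\log L)\le2.\tag{A.5}$$

Taking $\zeta=0$ in (A.4) now bounds $\mathcal A'$ above by a constant depending only on $d$, which we call $C_1$. For the lower bound, (A.1) gives

$$a=Q_1(S_1a+\nabla\zeta)-\nabla Q\zeta.$$

By (A.5), $\lambda_0^2\|Q_1\mathcal A^{-1}Q_1^*\|\le2$. Since $\|\nabla\|^2\le4d$, we obtain $\mathcal A'\ge1/(8d)$.

For the decay we use the argument of Combes and Thomas (1973). The Poincaré inequality on the cubes $\square_y$ gives

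$$\langle\zeta,\Gamma^{-1}\zeta\rangle\ge c\|\zeta\|_*^2,\qquad\|\zeta\|_*^2:=|\nabla\zeta|^2+L^{-2}|\zeta|^2.$$

In particular $c\le\Gamma\le CL^2$. Conjugate by $\exp\{\kappa\cdot x/L\}$ with $|\kappa|\le\gamma_0$. This changes $\nabla$ and $\lambda_0Q$ by operators of norm at most $C\gamma_0/L$, and it changes $\mathcal A$ by $o(1)$ as $L\to\infty$. The form of $\Gamma^{-1}$ thus changes by at most $(C\gamma_0+o(1))\|\zeta\|_*^2$, with $C$ independent of $C_2$. For small $\gamma_0$ it remains coercive, and the conjugate of $\nabla\Gamma\nabla^*$ is bounded independently of $C_2$. The same is then true of

$$\mathcal A'=\lambda_0^{-2}S_1^*(\mathcal A-\mathcal A\nabla\Gamma\nabla^*\mathcal A)S_1.$$

This determines $C_2$ and proves the claim.

We put $\mathcal A_0:=I$ and $\mathcal A_{j+1}:=\mathcal A_j'$, and write $\mathcal A=\mathcal A_j$. The same conjugation, together with $\Gamma^{1/2}=\frac2\pi\int_0^\infty(\Gamma^{-1}+t^2)^{-1}dt$, shows that the kernels of $\Gamma^{1/2}$ and $Y$ are at most $L^Ce^{-c\,\mathrm{dist}/L}$.

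*Two pointwise estimates.* Let $a$ be a coarse plane wave of unit amplitude. The amplitude of $S_1a$ at $k$ is at most $Cq(k)^2/L$. By (A.4), the amplitude of $QYa$ is at most $C$, and that of $(S_1+\nabla Y)a$ at $l=0$ is at most $C/L$. The symbol $\hat\Delta$ of $\nabla^*\mathcal A\nabla$ is comparable to $|k|^2$, and

$$\nabla^*\mathcal A\nabla Ya=-\nabla^*\mathcal AS_1a-\lambda_0^2Q^*QYa.$$

For $l\ne0$, the amplitude of $(S_1+\nabla Y)a$ is therefore at most $CL^{-1}(q(k)^2+|q(k)|/|l|)$. By (A.2), these amplitudes have sum at most $C/L$ even after multiplication by $|l|^{1/2}$. Integration over $k'$ shows that the kernel $\mathsf k$ of $S_1+\nabla Y$ satisfies, for parallel bonds $e,e'$,

$$|\mathsf k(e,\cdot)|\le CL^{-1},\qquad|\mathsf k(e,\cdot)-\mathsf k(e',\cdot)|\le CL^{-3/2}|e-e'|^{1/2}.\tag{A.6}$$

Let $g$ be the inverse Fourier transform of $1/\hat\Delta$. It is bounded because $d\ge3$. For fixed $k'$, the operator $\Gamma^{-1}$ is the diagonal matrix $\hat\Delta(k)$ plus the rank-one matrix $L^{-2}qq^{\mathsf T}$. Inverting it gives

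$$|\Gamma(x,x')-g(x-x')|\le CL^{-d}\int\frac{L^{-2}\big(\sum_l|q|/\hat\Delta\big)^2}{1+L^{-2}\sum_lq^2/\hat\Delta}\,dk'\le CL^{2-d}\int\frac{dk'}{|k'|^2}\le\frac CL.\tag{A.7}$$

*An exact isometry.* Put $c_1:=(16d)^{-1/2}$ and $\mathcal C:=(\mathcal A-c_1^2)^{1/2}$. Its symbol is analytic in a fixed strip, so its kernel decays exponentially. Let $\alpha_b(e)^2$ be half the number of endpoints of $e$ in $b$. For $e\subseteq b^+$, let $\alpha_b^+(e)^{-2}$ be the number of blocks $b'$ with $e\subseteq b'^+$, and put $\alpha_b^+(e)=0$ otherwise. Define

$$V_ba:=(\alpha_b\,\mathcal Ca,\ c_1\alpha_b^+a),$$

retaining only the coordinates where the cutoffs are nonzero. Then $V=(V_b)_b$ satisfies $V^*V=\mathcal A$. Define $V'$ from $\mathcal A'$ in the same way.

For arbitrary $(v',w)$, put $a:=\lambda_0^{-1}\mathcal A'^{-1}V'^*v'$ and $\zeta:=Ya+\Gamma^{1/2}w$. Define

$$\bar T(v',w):=\big(V(S_1a+\nabla\zeta),\ -\lambda_0Q\zeta,\ v'-\lambda_0V'a\big).$$

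The three components are indexed by $b$, $y$ and $B$. By (A.4), the first two have total squared norm $|\lambda_0V'a|^2+|w|^2$. Since $\lambda_0V'a$ is the orthogonal projection of $v'$ onto the range of $V'$, the map $\bar T$ is an isometry. By (A.6), its block from $v'_B$ to the index $b$ has norm at most $M^CL^{-d/2}$.

Put $\bar H:=S+Y\nabla$ and $\xi=\bar H\psi+\Gamma^{1/2}w$. Then (A.1) gives

$$\bar T(\lambda_0V'\nabla\psi,w)=(V\nabla\xi,\ \lambda_0(\psi-Q\xi),\ 0).\tag{A.8}$$

*Truncation.* Every truncation below makes an error at most $L^Ce^{-cM}$. Choose $c_0$ so small that all these errors, including the corrections, are at most $\eta^5$. Put $\kappa_0:=(1-\eta^4)^{1/2}$ and $\lambda:=\lambda_0/\kappa_0$.

Let $v_b(\phi)$ be $V_b\nabla\phi$ with the kernel of $\mathcal C$ cut off at distance $M/2$. Then (i) holds. The lower bound comes from the second component, and at level 0 nothing is cut off.

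Let $G$ be $\kappa_0\Gamma^{1/2}$ cut off at distance $LM/2$. Let $H$ be $\bar H$ cut off at the same distance, with the omitted part of row $x$ added to the entry $y$ for which $x\in\square_y$. Then $H1=1$, and (ii) and (iii) follow from (A.6) and (A.7).

Next cut off $\kappa_0\bar T$ at a distance of four blocks of $\Lambda'$. By (A.8), its value at $(v'(\lambda\psi),w)$ differs from

$$(v(\xi),\ \lambda_0(\psi-Q\xi),\ 0),\qquad\xi=H\psi+Gw,\tag{A.9}$$

by a small finite-range linear function of $(\psi,w)$. This function vanishes when $\psi$ is constant and $w=0$. By summing along paths, we can write it as a finite-range function of $(\nabla\psi,w)$. The gradient $\nabla\psi$ can be read off locally from the second component of $v'(\lambda\psi)$. So the discrepancy is a small finite-range function of $(v',w)$. We average this function over the signed permutations and subtract it.

The result is a covariant finite-range operator $T_0$ which takes the value (A.9) exactly. It satisfies

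$$I-T_0^*T_0=\eta^4I+E,$$

where $\|E\|\le C\eta^5$ and $E$ has range at most $R_1=R_1(d)$ blocks. Let $B^{R_1}$ be the cube of radius $R_1$ around $B$, and put

$$\Pi_B:=\eta^4(2R_1+1)^{-d}\mathbf 1_{B^{R_1}}+\tfrac12(\mathbf 1_BE+E\mathbf 1_B).$$

These operators are supported in $B^{R_1}$, satisfy $0\le\Pi_B\le C\eta^4$, and sum to $I-T_0^*T_0$. Let $T$ be obtained from $T_0$ by appending $\Pi_B^{1/2}\omega$ to the component with index $B$. Then $T^*T=I$, and (iv) holds for a suitable $R=R(d)$. This proves Lemma 1. $\square$
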